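\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bU}{\mathbf{U}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\title{Flat bundles over a fixed base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mann showed that the Euler classes of Seifert fibered 3-manifolds take unbounded values on flat bundles over one fixed surface. We extend this to all degrees and to all closed fibers of dimension at least three. Every closed, oriented, smooth manifold receives a single degree one map along which \emph{every} bundle with such a fiber pulls back to a flat topological bundle. We deduce this by proving that Thurston's theorem on the homology of homeomorphism groups holds for arbitrary infinite products of these groups.
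\end{abstract}

\setcounter{section}{1}
\bigskip

A bundle with fiber a closed topological manifold $M$ is \emph{flat} if its structure group reduces to the discrete group $\Homeo(M)^\delta$. By a theorem of Thurston \cite{Thurston, McDuff}, the map $B\Homeo(M)^\delta\to B\Homeo(M)$ is acyclic. So any $M$ bundle over a closed, oriented, smooth manifold $X$ becomes flat after pulling back along some degree one map $X'\to X$. Freedman \cite{Freedman} has studied how far the topology of $X'$ can be controlled. In these results $X'$ depends on the bundle, and for $M=S^1$ it must: the Milnor--Wood inequality \cite{Milnor, Wood} bounds the Euler number of a flat circle bundle in terms of its base.

Mann \cite{Mann} found the opposite behavior for Seifert fibered 3-manifolds $M$ in which rotation of the fibers gives a $\Z$ factor of $\pi_1(\Homeo_0(M))$. The resulting Euler class in degree two is unbounded, already on flat bundles over a surface of genus $3$. Monod and Nariman \cite{MN} later proved that $H^4_b(\Homeo_0(S^3);\R)=0$, so that the Euler and Pontryagin classes of flat $S^3$ bundles are unbounded. There are further unboundedness results for spheres and Euclidean spaces in \cite{FMN, Zhou}. Unboundedness of a class does not by itself produce a fixed base, and Monod and Nariman ask for flat $S^3$ bundles with unbounded Euler number over a given 4-manifold.

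Our first result extends Mann's to all degrees and all circle actions in dimension at least three. Let $\mathsf e\in H^2(B\SO(2);\Z)$ be the Euler class.

\begin{thm}\label{euler thm}
For each $k\geq1$ there is a closed, connected, oriented $2k$-manifold $X_k$ with the following property. Let $M$ be a closed manifold of dimension at least $3$ with an action of $\SO(2)$, and let $\alpha\in H^{2k}(B\Homeo_0(M);\R)$ restrict to $c\,\mathsf e^k$. Then for every $m\in\Z$ there is a homomorphism $\rho:\pi_1(X_k)\to\Homeo_0(M)$ with
$$\langle\rho^*\alpha,[X_k]\rangle=cm.$$
In particular, if $c\neq0$ then $\alpha$ is unbounded as a class of the discrete group.
\end{thm}

Thus, in Mann's setting, each power of the Euler class takes every integer value over a fixed base. The Hopf action gives the same conclusion for the Euler class of $S^3$ bundles. More generally, if an action of a compact connected Lie group $K$ gives a homotopy equivalence $K\to\Homeo_0(M)$, then every nonzero real class of positive degree is detected on some circle, so the theorem applies to all of them.

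Theorem \ref{euler thm} follows from a statement which involves no symmetry of the fiber and no characteristic classes.

\begin{thm}\label{flat thm}
Let $X$ be a closed, connected, oriented, smooth manifold. There are another such manifold $X'$ and a degree one map $f:X'\to X$ such that $f^*\xi$ is flat for every bundle $\xi$ over $X$ whose fiber is a closed topological manifold of dimension at least $3$.
\end{thm}

The map $f$ is independent of the bundle, of its fiber, and of the dimension of the fiber. The monodromy is arbitrary, and nonsmoothable 4-manifolds are allowed as fibers. To obtain this uniformity we treat all bundles at once, using the following main result.

\begin{thm}\label{product thm}
For any family $(M_i)_{i\in I}$ of closed topological manifolds of dimension at least $3$, the map
$$B\Big(\prod_{i}\Homeo(M_i)\Big)^\delta\longrightarrow\prod_{i}B\Homeo(M_i)$$
is acyclic, that is, its homotopy fiber has the integral homology of a point.
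\end{thm}

For finite $I$ this is Thurston's theorem. For infinite $I$ the restriction on dimension is sharp. The statement fails for infinitely many circles by the Milnor--Wood inequality. It also implies that $\prod_i\Homeo_0(M_i)$ is perfect. It therefore fails for infinitely many copies of an orientable surface of positive genus, where commutator length is unbounded by Bowden--Hensel--Webb \cite{BHW}.

\paragraph{Outline and sources.}
We prove that products of certain groups of isotopies are acyclic as discrete groups. First we move homology classes onto \emph{thin} sets, which lie in handlebodies of less than half the dimension. The tool is Mann's device of cutting up a flow along fibers by functions on the base. We apply it to radial flows in charts, with covers in the style of Ostrand \cite{Ostrand}. Then we kill the thinly supported classes by displacement. This step uses Mather's infinite repetition \cite{Mather}, and is a higher degree relative of the uniform perfectness arguments of Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{Tsuboi}. Expressing uniformity through infinite products is familiar from algebraic $K$-theory, see \cite{KW}.

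Section \ref{prelim sec} collects the algebraic and topological lemmas. The theorems are proved in Section \ref{proof sec}.

\section{Preliminaries}\label{prelim sec}

An \emph{isotopy} of a manifold $N$ is a compactly supported path of homeomorphisms starting at the identity, and $\Homeo_0(N)$ is the group of endpoints of isotopies. A \emph{chart} is an open subset identified with $\R^n$. Each closed manifold is given a metric. We write $C^\eta$ for the closed $\eta$-neighborhood of $C$, and $\|f\|=\sup_y d(y,f(y))$.

\subsection{Homology of groups}

Homology is that of discrete groups, with integer coefficients. A group is \emph{$k$-acyclic} if $H_j=0$ for $0<j\leq k$. The following facts are standard; for the complexes in (d), compare \cite{AH}.

\begin{lem}\label{homology lem}
Let $\Gamma$ be a group and $k\geq1$.
\begin{enumerate}[(a)]
\item If $A\lhd\Gamma$ is $(k-1)$-acyclic, then $H_k(A)_\Gamma\to H_k(\Gamma)\to H_k(\Gamma/A)\to0$ is exact. The first map is injective if the extension splits.
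\item If $\Gamma=AA'$ with $A,A'$ normal, and $A$ and $A\cap A'$ are $(k-1)$-acyclic, then $H_k(A)\oplus H_k(A')\to H_k(\Gamma)$ is onto.
\item If $\Gamma$ is $(k-1)$-acyclic and $\rho,\rho':\Gamma\to\Gamma'$ have commuting images, then their pointwise product induces $\rho_*+\rho'_*$ on $H_k$.
\item Let $\mathcal A$ be a collection of $(k-1)$-acyclic subgroups, closed under finite intersections. Form the simplicial complex whose simplices are the finite subsets of cosets $gA$, $A\in\mathcal A$. If it is contractible, then the images of the $H_k(A)$ generate $H_k(\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the Hochschild--Serre spectral sequence. For (b), apply (a) to $A\lhd\Gamma$ and to $A\cap A'\lhd A'$. Part (c) follows from the K\"unneth formula.

In (d), $\Gamma$ acts freely on the contractible simplicial set of tuples lying in a coset, with quotient $\bigcup_A BA$. By Mayer--Vietoris and induction on the number of terms, a finite union of the $BA$ has no reduced homology below degree $k$, and its $H_k$ is generated by that of its terms.
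\end{proof}

The next lemma is needed only to make our results independent of the dimension of the fiber.

\begin{lem}\label{wreath lem}
Let $(G_i)$ be a family of acyclic groups and let $z\in H_k(\prod_iG_i)$, $k\geq1$. There are integers $m_i\geq1$ such that $z$ maps to zero in $H_k(\prod_i(G_i^{m_i}\rtimes\mathfrak S_{m_i}))$, where $G_i$ is included as the first factor and $\mathfrak S_m$ is the symmetric group.
\end{lem}

\begin{proof}
For a family of sets $S=(S_i)$, let $\mathcal F(S)$ be the product of the free symmetric monoidal groupoids on the $S_i$. (In each factor the objects are words and the morphisms are permutations of letters.) Let $K(S)$ be the associated connective spectrum \cite{Segal}.

A family of homomorphisms $\N[S_i]\to\N[S'_i]$ of free commutative monoids determines a symmetric monoidal functor $\mathcal F(S)\to\mathcal F(S')$, uniquely up to monoidal isomorphism. So $\pi_jK$ is a functor of such families. It preserves finite direct sums, because $\mathcal F(S\sqcup S')\simeq\mathcal F(S)\times\mathcal F(S')$, and is therefore additive on morphisms. Every integer matrix is a difference of nonnegative ones, so $\pi_jK$ extends to an additive functor of the family of free abelian groups $\Z[S_i]$.

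Now let $S_{i,\bullet}$ be the nerve of $G_i$. The map to the nerve of the trivial group is a chain homotopy equivalence on integral chains, and additive functors preserve chain homotopy equivalences. By the spectral sequence of a simplicial spectrum, $|K(S_\bullet)|\to K(*)$ is an equivalence. The source is the spectrum associated with the $E_\infty$ monoid
$$\mathcal M=\coprod_{(m_i)}B\prod_i(G_i^{m_i}\rtimes\mathfrak S_{m_i}).$$
By the group completion theorem \cite{MS}, its infinite loop space has homology $H_*(\mathcal M)[\pi_0(\mathcal M)^{-1}]$. This ring is thus unchanged when all the $G_i$ are mapped to the trivial group. Since that map kills $z$, the class $z$ is annihilated by an element of $\pi_0(\mathcal M)$, as claimed.
\end{proof}

\subsection{Fragmentation}

We use the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK} in this form. Let $B\subset M$ be a chart, $K\subset B$ compact, and $D'$ a neighborhood of a closed set $D$. On the embeddings $B\to M$ close to the inclusion there is a continuous operation $e\mapsto\bar e$, fixing the inclusion, such that $\bar e=e$ off a fixed compact subset of $B$, $\bar e=\id$ on $K$, and $\bar e=\id$ on $D\cap B$ whenever $e=\id$ on $D'\cap B$. We also use two corollaries from \cite{EK}: isotopy extension, and the fact that $\Homeo_0(N)$ is generated by homeomorphisms compactly supported in charts.

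\begin{lem}\label{frag lem}
Let $M$ be a closed $n$-manifold and $\eta>0$. There is a cover by charts $B_1,\dots,B_p$ of diameter less than $\eta$, which fall into $n+1$ families of pairwise disjoint charts, with the following property. On a neighborhood of $\id$ in $\Homeo(M)$ there are continuous maps $e\mapsto e^{(j)}$, fixing $\id$, such that
$$e=e^{(1)}\cdots e^{(p)},\qquad \sum_j\|e^{(j)}\|<\eta,$$
the factor $e^{(j)}$ is supported in a fixed compact subset of $B_j$, and $e^{(j)}$ depends only on the restriction of $e$ to $B_j^\eta$.
\end{lem}

\begin{proof}
Put $\delta=\eta/(n+1)$. Call a compact set \emph{sparse} if it lies in a finite disjoint union of charts of diameter less than $\delta$. A sparse set $C$ has a neighborhood $C'$ consisting of a closed round ball in each of these charts. It stays sparse when finitely many points are added, with no increase in the largest diameter of a chart used.

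Let $F$ be a finite disjoint union of sufficiently small cubes in a fixed compact part of some chart. A small homeomorphism shrinks $F$ arbitrarily close to the centers of the cubes and keeps $C$ inside $C'$. So $C\cup F$ is sparse. Any cube is covered by $n+1$ such sets $F$. Treating in turn finitely many cubes which cover $M$, we cover $M$ by $n+1$ sparse sets. This gives the charts, which we number family by family.

Choose compact sets $K_j\subset B_j$ covering $M$. Apply the deformation theorem in the charts of the first family. It writes $e$ as a product of homeomorphisms $e\bar e^{-1}$ supported in these charts, and a remainder which is the identity on fixed neighborhoods of the corresponding $K_j$. Repeat with the remainder and the next family, keeping it the identity on slightly smaller neighborhoods of the earlier $K_j$. After $n+1$ rounds the remainder is trivial. Each round enlarges the domain of dependence by at most $\delta$. The bound on the sum holds near $\id$ by continuity.
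\end{proof}

We will use the following consequence repeatedly. If $e$ and $e'$ agree outside a compact set $C$, then
\begin{equation}\label{local eq}
e^{(j)}=e'^{(j)}\ \text{ unless }\ B_j\subset C^{2\eta}.
\end{equation}
Hence corresponding subproducts of the two factorizations agree outside $C^{3\eta}$.

\subsection{Thin sets}

Let $N$ be a manifold of dimension $n\geq3$, without boundary but possibly noncompact. Put $h=\max(1,\lfloor n/2\rfloor-1)$. Then $2h<n\leq5h$, and $2h+2\leq n$ if $n\geq4$.

\begin{defi}
A \emph{handlebody} in $N$ is a compact codimension zero submanifold with bicollared boundary, built from handles of index at most $h$. A compact set is \emph{thin} in $N$ if it lies in the interior of a handlebody in $N$. A \emph{$j$-web} is a compact subset of a finite union of simplices of dimension at most $j$, each linear in some chart.
\end{defi}

Thinness is invariant under homeomorphisms of $N$, and a thin set has thin neighborhoods. We need two facts about topological manifolds.

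The first is general position: an $h$-web can be moved off an $(n-h-1)$-web by an arbitrarily small isotopy supported near their intersection. Indeed, a locally tame $h$-dimensional polyhedron in a chart can be made PL by a small isotopy supported near it (\cite{Bing, Moise} for $n=3$, \cite{Gluck} for $2h+2\leq n$). One then uses PL general position, one pair of simplices at a time.

The second is that a manifold of dimension $n\neq4$ has a locally finite handle decomposition relative to its boundary \cite{Moise, KS, Quinn}. For $n=4$ this holds after deleting a point from each compact component, since the result is smoothable \cite{Quinn}.

\begin{lem}\label{thin lem}
Let $W\subset N$ be a handlebody.
\begin{enumerate}[(a)]
\item $W$ can be moved off any $(n-h-1)$-web by an isotopy supported in a given neighborhood of $W$.
\item The union of a thin set and an $h$-web is thin.
\item There is $s\in\Homeo_0(N)$ such that the sets $s^l(W)$, $l\geq0$, are pairwise disjoint.
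\end{enumerate}
\end{lem}

\begin{proof}
If $W_1$ is $W_0$ with one handle attached, then an isotopy supported near $W_1$ shrinks it into any given neighborhood of the union of $W_0$ and the core. The part of the core outside an open neighborhood of $W_0$ is a web.

(a) We may equally move the web off $W$. Once it misses the earlier handles, move it off the next core by general position, and then off that handle by the inverse of a shrinking isotopy.

(b) Let $C\subset\Int W$ be compact and let $L$ be an $h$-web. Extend the handle decomposition of $W$ over $N$; if $n=4$, first delete a closed discrete set missing $W\cup L$. Take a finite part $N_0$ containing $W\cup L$ in its interior. Reorder the new handles so that those of index at most $h$ come first. Together with $W$ they form a handlebody $W'$. The remaining handles, viewed from $\partial N_0$, have index at most $n-h-1$. As in (a), an isotopy fixing $C$ moves $L$ off them and into $\Int W'$.

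(c) Let $W^+$ be $W$ with an exterior collar. We move a copy of $W$ off $W$ inside $\Int W^+$, by induction on the handles of the copy. Since $h\leq n-h-1$, part (a) moves the next core off $W$ while fixing the earlier handles, and then we shrink. Precomposing with an isotopy that takes $W^+$ to $W$ gives $s$ with $s(W^+)\subset W^+\setminus W$. This $s$ has the required property.
\end{proof}

A \emph{shell} is a set $S^{n-1}\times J$ in the polar coordinates of a chart, with $J\subset(0,\infty)$ a compact interval. A \emph{radial flow} is a flow $r_t$ supported in a shell and preserving each ray. For continuous $\lambda:S^{n-1}\to\R$, let $r_\lambda$ act by $r_{\lambda(\omega)}$ on the ray through $\omega$.

Let $T$ be a skeleton of a geodesic triangulation of $S^{n-1}$, let $T^*$ be the dual skeleton, and let $F$ be a compact set missing $T^*$. Pushing along join lines gives a radius-preserving isotopy of the chart that moves $F\times J$ into any given neighborhood of $T\times J$. We call it a \emph{squeeze}. It is small if the triangulation is fine, regardless of $F$ and the neighborhood.

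\begin{lem}\label{absorb lem}
Let $D_1,\dots,D_m$ be thin and let $S^{n-1}\times J$ be a shell. There are closed sets $F_j\subset S^{n-1}$ such that each $D_j\cup(F_j\times J)$ is thin, and each point of $S^{n-1}$ is interior to all but at most four of the $F_j$.

Consequently, given a compact set $D\subset N$, the $D_j$ can be enlarged to thin sets so that each point of $D$ is interior to all but at most four of them.
\end{lem}

\begin{proof}
Choose thin neighborhoods $D_j^+$ of $D_j$. Let $T$ be the $(h-1)$-skeleton of a fine triangulation. Each simplex of $T^*$ spans a subspace of $\R^n$ of codimension at least $h$. Since $5h\geq n$, there are rotated copies $(T_j,T_j^*)$ such that any five of the $T_j^*$ have empty intersection. Let $F_j$ be the complement of a small open neighborhood of $T_j^*$.

The set $D_j^+\cup(T_j\times J)$ has a thin neighborhood by Lemma \ref{thin lem}(b). A squeeze takes $F_j\times J$ into this neighborhood and keeps $D_j$ in $D_j^+$. So $D_j\cup(F_j\times J)$ is thin. For the last statement, cover $D$ by the interiors of finitely many shells and treat them in turn.
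\end{proof}

\begin{lem}\label{perm lem}
Let $n\geq4$, and let $W$ and $s$ be as in Lemma \ref{thin lem}(c). For every $\pi\in\mathfrak S_m$ there is $b\in\Homeo_0(N)$ with $bs^l=s^{\pi(l)}$ on $W$ for $1\leq l\leq m$.
\end{lem}

\begin{proof}
Let $W_1,W_2$ be any handlebodies with open neighborhoods $A_1,A_2$, and let $b\in\Homeo_0(N)$. We claim that there are $u_i\in\Homeo_0(A_i)$ and $f\in\Homeo_0(N)$ with $f=b$ near $u_1(W_1)$ and $f=\id$ near $u_2(W_2)$. The claim passes to products: treat each new factor inside the (transported) neighborhoods on which agreement has already been obtained.

Suppose first that $b=r_1$ for a radial flow with shell $S^{n-1}\times J$. Let $T$ be the $h$-skeleton of a fine triangulation. Both $T\times J$ and $T^*\times J$ are $(n-h-1)$-webs. Use Lemma \ref{thin lem}(a) to move $W_1$ off $T^*\times J$ and $W_2$ off $T\times J$, and then squeeze $W_1$ towards $T\times J$. The squeeze is small, so by isotopy extension its effect on $W_1$ is realized in $\Homeo_0(A_1)$. Now no segment $\{\omega\}\times J$ meets both handlebodies, and we can take $f=r_\lambda$ for a suitable $\lambda$.

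Next suppose that $b$ is compactly supported in a chart. Move $W_2$ off the origin and shrink $A_2$ to miss a ball about the origin. There is a radial flow such that $b_0=r_1br_{-1}$ is supported in this ball. Then $b=r_{-1}b_0r_1$, and $b_0$ is already the identity on $A_2$. This proves the claim.

If $W_2$ misses $W_1$ and $b(W_1)$, choose $A_2$ to miss $A_1$ and $b(A_1)$. Then $(bu_1b^{-1})^{-1}u_2^{-1}fu_1u_2$ equals $b$ on $W_1$ and $\id$ on $W_2$. This allows us to move the sets $s^l(W)$ to their required positions one at a time, fixing those already placed.
\end{proof}

\section{Proof of Theorems \ref{euler thm}, \ref{flat thm} and \ref{product thm}}\label{proof sec}

Let $Q=[0,1]^q$, let $M$ be a closed manifold, and let $U\subset Q\times M$ be open, with slices $U_x\subset M$. Let $P(U)$ be the group, under pointwise composition, of continuous maps
$$g:[0,1]\times Q\to\Homeo(M)$$
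that are the identity on $[0,a]\times Q$ for some $a>0$, and whose support lies in $U$. Here $\supp g$ is the closure in $Q\times M$ of the set of $(x,y)$ such that $g(t,x)$ moves $y$ for some $t$. For a family $\bU=(U_i\subset Q\times M_i)$, with a common $Q$, put $P(\bU)=\prod_iP(U_i)$.

\begin{thm}\label{path thm}
If every $M_i$ has dimension at least $3$, then the discrete group $P(\bU)$ is acyclic.
\end{thm}

We first show that this implies the results of the introduction.

\begin{proof}[Proof of Theorem \ref{product thm}]
Let $G=\prod_i\Homeo(M_i)$ and let $G_p$ be the discrete group of continuous maps $\Delta^p\to G$. The realization of $p\mapsto BG_p$ is weakly equivalent to $\prod_iB\Homeo(M_i)$. A map is acyclic exactly when it is a homology isomorphism for all local coefficients on the target. So it suffices to show that $G^\delta\to G_p$ is a homology isomorphism with coefficients in any $\pi_0(G)$-module. Evaluation at a vertex shows that it is injective on homology.

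Identify $\Delta^p$ with a cube $Q$ and take $U_i=Q\times M_i$. Evaluation at $t=1$ gives a homomorphism $P(\bU)\rtimes G^\delta\to G_p$. It has a section $g\mapsto g\circ\kappa_t$, where $\kappa_t:Q\to Q$ is a homotopy that maps $Q$ to a fixed point for $t\leq1/2$ and ends at the identity. So it is onto on homology. Since $P(\bU)$ is acyclic and acts trivially on the coefficients, $G^\delta\to P(\bU)\rtimes G^\delta$ is a homology isomorphism. This gives surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat thm}]
The isomorphism classes of the bundles in question form a set. Together their classifying maps give a map $X\to\prod_iB\Homeo(M_i)$. Let $\widehat X\to X$ be the homotopy pullback of the map in Theorem \ref{product thm}. It is a homology isomorphism, hence an isomorphism on oriented bordism. So there are a closed oriented smooth manifold $X'$ and a map $X'\to\widehat X$ whose composite $f:X'\to X$ is bordant to $\id_X$. Taking connected sums, we may assume $X'$ is connected. The classifying map of each $f^*\xi$ factors through the corresponding $B\Homeo(M_i)^\delta$.
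\end{proof}

\begin{proof}[Proof of Theorem \ref{euler thm}]
Let $X$ be the connected sum of $\C P^{k-1}\times S^2$ and $k-1$ copies of $\C P^k$. Denote the standard degree two classes by $y,y'$ on the first summand and $y_1,\dots,y_{k-1}$ on the others. If $m=ka+r$ with $0\leq r<k$, the $k$th power of $y+ay'+y_1+\dots+y_r$ evaluates to $m$. Take the circle bundle with this Euler class and form the associated $M$ bundle. Its pullback to $X_k=X'$ is flat. After conjugation in $\Homeo(M)$, the holonomy classifies this pullback as a $\Homeo_0(M)$ bundle, so $\alpha$ evaluates to $cm$.
\end{proof}

The rest of the paper proves Theorem \ref{path thm}. We begin with three observations.
\begin{enumerate}[(i)]
\item Every open cover of $Q$ has a finite open refinement that falls into $2^q$ families of pairwise disjoint sets.
\item For continuous $\chi:Q\to[0,1]$, the formula $(\varphi_\chi g)(t,x)=g(\chi(x)t,x)$ defines an endomorphism of $P(U)$ which does not enlarge supports. If $\chi_c$ are the partial sums of a partition of unity, then $g$ is the product of the elements $(\varphi_{\chi_{c-1}}g)^{-1}\varphi_{\chi_c}g$. So we can factor $g$ according to any open cover of $Q$.
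\item Let $E\subset Q$ and $N\subset M$ be open. Conjugation by $s\in\Homeo_0(N)$ agrees with an inner automorphism on any finitely generated subgroup of $P(E\times N)$. Indeed, run an isotopy to $s$ before the generators start to move, and cut it off as in (ii) away from their supports. So such conjugations act trivially on the homology of any product of these groups.
\end{enumerate}

\subsection{Reduction to thin supports}

Define a simplicial complex $V(U)$ with vertex set $P(U)$ as follows. A finite set is a simplex if each $x\in Q$ has a neighborhood $E$, and a thin set $C$ in $U_x$, such that its members agree outside $C$ for all parameters in $[0,1]\times E$. By compactness, this holds if and only if the set lies in a coset $gP(U')$, where the closure of $U'$ lies in $U$ and each of its slices is thin in the corresponding $U_x$.

We will contract finite subcomplexes of $V(U)$ in a way whose combinatorics does not depend on $U$ or $M$. The basic move is the next lemma. In it, $Z$ is a finite set with some nonempty subsets called \emph{cells}. A \emph{chain} from $S$ to $S'$ is a sequence of cells, each meeting the next, of which the first meets $S$ and the last meets $S'$.

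\begin{lem}\label{move lem}
Suppose given a thin set $D_\tau\subset N$ for each cell $\tau$, disjoint sets $S,S'\subset Z$, and a homeomorphism $b$ compactly supported in a chart $B\subset N$. Assume that every chain of at most four cells from $S$ to $S'$ contains a cell with $B\subset D_\tau$. Then there are isotopies $\beta_v$ of $B$, for $v\in Z$, and thin sets $D'_\tau\supset D_\tau$ such that:
\begin{enumerate}[(a)]
\item the $\beta_v(t)$ with $v\in\tau$ agree outside $D'_\tau$, for all $t$;
\item the $\beta_v$ with $v\in S$ are equal and end at $b$, and those with $v\in S'$ are trivial.
\end{enumerate}
\end{lem}

Isotopies satisfying (a) can be built in stages. If homeomorphisms $f_v$, $v\in\tau$, agree outside $C$, then the \emph{transported} set $f_v(C)$ does not depend on $v$. Nor does $f_v^{-1}(D)$, for any $D\supset f_v(C)$. So we may continue by composing on the left with isotopies that agree outside a thin enlargement $D$ of the transported set. The concatenated isotopies then agree, at all times, outside the thin set $f_v^{-1}(D)\supset C$.

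\begin{proof}
By Lemma \ref{thin lem}(b), enlarge every $D_\tau$ to contain a small ball $B_0$ about the origin of $B$. Choose a radial flow in $B$, with shell $S^{n-1}\times J$, such that $r_1(\supp b)\subset\Int B_0$.

Take $F_\tau$ from Lemma \ref{absorb lem}, replacing it by $S^{n-1}$ when $B\subset D_\tau$. Call $\tau$ \emph{active} at $\omega\in S^{n-1}$ if $\omega\notin\Int F_\tau$. At most four cells are active at $\omega$, so by hypothesis no chain of active cells joins $S$ to $S'$. Hence there is a function $Z\to\{0,1\}$ that is $1$ on $S$, is $0$ on $S'$, and is constant on each active cell. The same function works at all points near $\omega$. A partition of unity now gives continuous functions $\lambda_v:S^{n-1}\to[0,1]$, equal to $1$ for $v\in S$ and to $0$ for $v\in S'$, such that the $\lambda_v$ with $v\in\tau$ agree outside $F_\tau$.

The first stage is $r_{t\lambda_v}$. For $v\in\tau$ these isotopies agree outside the thin set $D_\tau\cup(F_\tau\times J)$.

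In the second stage, apply to every $v\notin S'$ the Alexander isotopy in $B_0$ from $\id$ to $r_1br_{-1}$. This creates disagreement only on cells meeting $S'$. The thin set of such a cell has not been moved, so it still contains $B_0$.

All these isotopies preserve $B$, so the transported sets still satisfy the hypothesis. For the third stage, repeat the first with the reversed flow and new functions $\lambda_v$. For $v\in S$ the endpoint is $r_{-1}(r_1br_{-1})r_1=b$.
\end{proof}

Let $Y$ be a finite simplicial complex. For a vertex $v$ of a subdivision $Y'$, let $\bar v$ be a vertex of $Y$ whose barycentric coordinate at $v$ is largest. Fix $Y'$ so fine that, for every simplex $\tau$ of $Y'$, the set
$$\sigma(\tau)=\{\bar v: v\text{ is within four edges of }\tau\}$$
is a simplex of $Y$. The map $v\mapsto\bar v$ is a simplicial approximation to the identity. These choices depend only on $Y$.

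\begin{lem}\label{local lem}
Let $w\mapsto g_w$ be a simplicial map $Y\to V(U)$, and let $x_0\in Q$. There are a neighborhood $E$ of $x_0$, a compact set $D$ with $E\times D\subset U$, and continuous maps
$$g_v^l:[0,1]\times E\to\Homeo(M)\qquad(v\text{ a vertex of }Y',\ 0\leq l\leq10),$$
supported in $D$ and trivial for small $t$, with $g^0_v=g_{\bar v}$ and $g_v^{10}=\id$, satisfying the following condition. For each simplex $\tau$ of $Y'$ and each $l\geq1$, all the $g_v^{l-1}$ and $g_v^l$ with $v\in\tau$ agree outside a single set that is thin in $\Int D$.
\end{lem}

\begin{proof}
Put $N=U_{x_0}$. It suffices to work with sets that are thin in $N$, since at the end we can take $D\subset N$ large and shrink $E$. For small $E$, the $g_w$ are supported over $E$ in a compact set $K\subset N$, and those with $w$ in a simplex $\sigma$ agree over $E$ outside a thin set $C_\sigma$. Fix $\eta_0>0$ such that $K^{\eta_0}\subset N$ and every $C_\sigma^{\eta_0}$ is thin. Write $\gamma_w(t)=g_w(t,x_0)$.

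\medskip\noindent\emph{Step 1: contracting an approximation.}
Let $0<\epsilon<\eta_0$. We construct isotopies $\gamma'_w$ supported in $K^\epsilon$, with $\|\gamma_w(t)^{-1}\gamma'_w(t)\|<\epsilon$, such that those with $w\in\sigma$ agree outside $C_\sigma^\epsilon$. At the same time we construct $g_v^5,\dots,g_v^{10}$, independent of $x$, with $g_v^5=\gamma'_{\bar v}$.

Let $Z$ be the set of pairs $(v,l)$ with $5\leq l\leq10$. Its cells are the sets $\tau\times\{l-1,l\}$, for $\tau$ a simplex of $Y'$ and $l\geq6$. Put $\eta=\epsilon/6$. Start with all isotopies stationary at the identity. Assign the thin set $C_{\sigma(\tau)}^{5\eta}$ to $\tau\times\{5,6\}$, and the empty set to the other cells. These sets will only grow.

Apply Lemma \ref{frag lem} at scale $\eta$. Divide $[0,1]$ into intervals $[t_i,t_{i+1}]$ on which $\gamma_w(t_i)^{-1}\gamma_w(t)$ stays in the neighborhood of $\id$ given there. Suppose the construction is done up to time $t_i$, with $\gamma'_w(t_i)=\gamma_w(t_i)$, and let $e_w=\gamma_w(t_i)^{-1}\gamma_w(t_{i+1})$. During the next interval we move $\gamma'_w$, successively for $j=1,\dots,p$, from
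$$f_w=\gamma_w(t_i)\,e_w^{(1)}\cdots e_w^{(j-1)}\qquad\text{to}\qquad f_we_w^{(j)}.$$
For $w\in\sigma$ the $e_w$ agree outside $C_\sigma^\eta$. By \eqref{local eq}, the $e_w^{(j)}$ coincide unless $B_j\subset C_\sigma^{3\eta}$, and the $f_w$ agree outside $C_\sigma^{4\eta}$.

Fix $j$. Consider the equivalence relation on the vertices of $Y$ generated by lying in a common simplex $\sigma$ with $B_j\not\subset C_\sigma^{5\eta}$. For such $\sigma$ the chart $B_j$ misses $C_\sigma^{4\eta}$. So on each equivalence class $R$, both $e_w^{(j)}$ and $f_w|_{B_j}$ are independent of $w$, and hence so are
$$B=f_w(B_j)\qquad\text{and}\qquad b=f_we_w^{(j)}f_w^{-1}.$$
We treat the classes one at a time. If $b=\id$ there is nothing to do; otherwise $B_j\subset K^{2\eta}$. Let $S=\{(v,5):\bar v\in R\}$, and let $S'$ consist of the rest of level $5$ and all of level $10$.

We check the hypothesis of Lemma \ref{move lem} for the transported thin sets. A chain of at most four cells from $S$ to $S'$ cannot reach level $10$. It starts with some cell $\tau\times\{5,6\}$ and ends at level $5$, so $\sigma(\tau)$ contains vertices both in $R$ and outside $R$. This forces $B_j\subset C_{\sigma(\tau)}^{5\eta}$. The transported set of the first cell therefore contains $B$, as required. Composing on the left with the isotopies of Lemma \ref{move lem} performs the desired move for $w\in R$, and leaves the other $\gamma'_w$ and level $10$ fixed.

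Throughout the $j$th move, $\gamma'_w$ is $f_w$ composed on the right with a homeomorphism supported in $B_j$. This homeomorphism is the same for all $w\in\sigma$ unless $B_j\subset C_\sigma^{5\eta}$. So these $\gamma'_w$ agree outside $C_\sigma^{5\eta}$, and $\|\gamma_w(t)^{-1}\gamma'_w(t)\|<3\eta$. This completes Step 1.

\medskip\noindent\emph{Step 2: reaching the approximation.}
Apply the last part of Lemma \ref{absorb lem} to five copies of each $C_\sigma^{\eta_0}$. We get thin sets $C_{\sigma,l}\supset C_\sigma^{\eta_0}$, $1\leq l\leq5$, such that the five open sets $O_l=\bigcap_\sigma\Int C_{\sigma,l}$ cover $K^{\eta_0}$. Choose a new $\eta<\eta_0/4$ such that every set of diameter at most $3\eta$ meeting $K^{\eta_0}$ lies in some $O_l$, and apply Lemma \ref{frag lem} at this scale.

Now carry out Step 1 with $\epsilon<\eta$ so small, and shrink $E$ so much, that
$$e_w(t,x)=g_w(t,x)^{-1}\gamma'_w(t)$$
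always lies in the neighborhood of $\id$ given by that lemma. For $w\in\sigma$ the $e_w$ agree outside $C_\sigma^\eta$. Their factors are trivial unless $B_j\subset K^{3\eta}$. For each such $j$ choose $l(j)$ with $B_j^\eta\subset O_{l(j)}$, and set
$$g_v^l=g_{\bar v}\prod_{l(j)\leq l}e_{\bar v}^{(j)}\qquad(0\leq l\leq5),$$
with the factors in their original order. Then $g_v^0=g_{\bar v}$ and $g_v^5=\gamma'_{\bar v}$. For fixed $l$, the $g_v^l$ with $v\in\tau$ agree outside $C_{\sigma(\tau)}^{4\eta}$. Also $g_v^{l-1}$ and $g_v^l$ agree outside $O_l$, because the factors together move points less than $\eta$. So all of them agree outside $C_{\sigma(\tau),l}$.
\end{proof}

Recall that two simplicial maps are \emph{contiguous} if the two images of each simplex lie in a common simplex. Contiguous maps are homotopic.

\begin{prop}\label{contract prop}
For any simplicial map $w\mapsto g_w$ from $Y$ to $V(U)$, the map $g:Y'\to V(U)$, $v\mapsto g_{\bar v}$, is joined to the constant map $\id$ by a sequence of $20\cdot2^q$ contiguities.
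\end{prop}

\begin{proof}
Refine the cover of $Q$ given by Lemma \ref{local lem} as in (i). Let $E_1,\dots,E_{2^q}$ be the unions of the families, and let $(\lambda_c)$ be a partition of unity with $\supp\lambda_c\subset E_c$. Fix $c$. The maps $g_v^l$ are now defined over $E_c$; put $u_v^l=(g_v^{l-1})^{-1}g_v^l$. For continuous $\theta:Q\to[0,10]$ supported in $E_c$, define $g[\theta]_v\in P(U)$ to be $g_{\bar v}$ outside $E_c$, and over $E_c$ by
$$g[\theta]_v(t,x)=g_v^{l-1}(t,x)\,u_v^l(at,x)\qquad\text{when }\theta(x)=l-1+a,\ \ 0\leq a\leq1.$$
Choose $\theta$ equal to $10$ on $\supp\lambda_c$, and such that near each point its values lie in a single interval $[l-1,l]$. The latter is arranged by composing with a monotone map of $[0,10]$ that sends a neighborhood of each integer to that integer.

Near any point, the two functions $\min(\theta,l-1)$ and $\min(\theta,l)$ take values in one common interval $[l'-1,l']$. So by Lemma \ref{local lem} the maps $g[\min(\theta,l)]$, $0\leq l\leq10$, form a sequence of ten contiguities from $g$ to $g[\theta]$. The last map is trivial over $\supp\lambda_c$.

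Let $\chi_c=\lambda_1+\dots+\lambda_c$. The endomorphisms $\varphi_\chi$ act simplicially on $V(U)$, and $\varphi_{\chi_{c-1}}g[\theta]=\varphi_{\chi_c}g[\theta]$. Hence $\varphi_{\chi_{c-1}}g$ and $\varphi_{\chi_c}g$ are joined by twenty contiguities. Since $\varphi_0g=\id$ and $\varphi_1g=g$, the proposition follows.
\end{proof}

\subsection{Infinitesimal isotopies}

To compare nearby homomorphisms we need one more acyclic group. For $g\in P(U)$ put $\|g\|=\sup_{t,x}\|g(t,x)\|$. Let $\nu(U)$ be the group of sequences $(g_j)$ in $P(U)$, modulo eventual equality. Let $\mu(U)$ be the subgroup represented by sequences with $\|g_j\|\to0$ and with supports in a common compact subset of $U$. The constant sequences normalize $\mu(U)$, so $\mu(U)\rtimes P(U)\subset\nu(U)$.

\begin{lem}\label{small lem}
If all the $M_i$ have the same dimension $n$, then $\prod_i\mu(U_i)$ is acyclic.
\end{lem}

\begin{proof}
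For open sets $U',U''\subset U$, the subgroups $\mu(U')$ and $\mu(U'')$ are normal in $\mu(U)$, and
\begin{equation}\label{lattice eq}
\mu(U')\cap\mu(U'')=\mu(U'\cap U''),\qquad\mu(U')\mu(U'')=\mu(U'\cup U'').
\end{equation}
For the second equality, factor the terms of a sequence by Lemma \ref{frag lem} at a small fixed scale, and then by (ii) with a fine partition of unity. Each factor tends to the identity and is supported in a fixed small compact set near the original support, hence in $U'$ or in $U''$.

Next let $O$ be a finite disjoint union of open sets $E\times B$, with $B$ a chart. Any product of such groups $\nu(O)$ is acyclic, by Mather's argument \cite{Mather}. Indeed, a finitely generated subgroup of $P(E\times B)$ is supported in $E\times K$ for a compact $K\subset B$. Choose $s\in\Homeo_0(B)$ such that the $s^l(K)$ are disjoint and converge to a point. Then $\psi(g)=\prod_{l\geq0}s^lgs^{-l}$ is a homomorphism with $\psi(g)=g\cdot s\psi(g)s^{-1}$. By (iii) we may replace $s$ in this identity by an element of the group. The construction can be made in each coordinate of a product, and it descends to the quotient by eventual equality. A group in which every finitely generated subgroup admits such $\psi$ and $s$ is called binate, and binate groups are acyclic \cite{Berrick}.

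Assume by induction that all products as in the statement are $(k-1)$-acyclic, and let $z$ be a $k$-cycle in the bar complex of $\prod_i\mu(U_i)$. Its entries are supported in compact sets $C_i$. Choose compact neighborhoods $C_i^+\subset U_i$ of these. For each $m\geq1$, use (i) and Lemma \ref{frag lem} to cover $C_i$ by $2^q(n+1)$ sets $O_{i,m,c}\subset C_i^+$ of the above form, with charts of diameter less than $1/m$.

Consider the diagonal image $\hat z$ of $z$ in $\prod_{i,m}\mu(\bigcup_cO_{i,m,c})$. By \eqref{lattice eq} and Lemma \ref{homology lem}(b), it is homologous there to a sum over $c$ of cycles in $\prod_{i,m}\mu(O_{i,m,c})$. Each of these bounds in $\prod_{i,m}\nu(O_{i,m,c})$. So $\hat z=\partial y$ for a finite chain $y$ of $\prod_{i,m}\nu(U_i)$, whose entries in coordinate $(i,m)$ eventually have support in $C_i^+$ and norm at most $1/m$.

The relation $\hat z=\partial y$ follows from finitely many equations between words in the entries of $\hat z$ and $y$. Fix representing sequences. For each $(i,m)$, these equations and bounds hold for the $j$th terms once $j$ is large. Choose $m(i,j)\to\infty$ so slowly that, for each $i$ and all large $j$, they hold for the $j$th terms in coordinate $(i,m(i,j))$. These terms define a chain in $\prod_i\mu(U_i)$ with boundary $z$.
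\end{proof}

\subsection{Displacement}

\begin{proof}[Proof of Theorem \ref{path thm}]
We prove the theorem first for families of a fixed dimension $n\geq3$, and then for families in which all dimensions are at least $4$. The general case follows by the K\"unneth formula. In either case, assume by induction that $P(\bU)$ is $(k-1)$-acyclic for all families of the kind considered. We must show that $H_k(P(\bU))=0$.

Consider the subgroups $P(\bU')$ for which each $U'_i$ has closure in $U_i$ with thin slices. A finite set lies in a coset of one of them if and only if each of its coordinates is a simplex of $V(U_i)$. The subdivision and the number of steps in Proposition \ref{contract prop} do not depend on $i$. We may therefore apply it in all coordinates at once, and every finite subcomplex of the coset complex is null-homotopic. By Lemma \ref{homology lem}(d), it suffices to treat a class coming from one $P(\bU')$.

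For each $i$, every point of $Q$ has a neighborhood $E$ for which there are an open set $N\subset M_i$ and a handlebody $W\subset N$ with
$$U'_i\cap(E\times M_i)\subset E\times\Int W\subset E\times N\subset U_i.$$
Refine these covers as in (i). The subgroups of $P(\bU')$ supported over given open subsets of $Q$ are normal. By (ii), their products and intersections correspond to unions and intersections of the open sets. Lemma \ref{homology lem}(b) thus writes our class as a sum of $2^q$ classes, each of which factors through an inclusion
$$\iota:\ \Gamma=\prod_aP(E_a\times\Int W_a)\longrightarrow\Lambda=\prod_aP(E_a\times N_a).$$
It remains to show that $\iota_*z=0$ for $z\in H_k(\Gamma)$. Choose $s=(s_a)$ by Lemma \ref{thin lem}(c). The formulas below are read in each coordinate $a$.

\medskip\noindent\emph{Fixed dimension.}
Add a parameter $u\in[0,1]$, put $\widetilde U_a=[0,1]\times E_a\times\Int W_a$, and define homomorphisms $\Phi,\Phi_j:\Gamma\to\prod_aP(\widetilde U_a)$ by
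$$\Phi(g)(t,u,x)=g(ut,x),\qquad\Phi_j(g)(t,u,x)=g(\max(u-1/j,0)\,t,x).$$
The sequence $(\Phi_j)$ and the constant sequence $\Phi$ are two homomorphisms to $\prod_a\big(\mu(\widetilde U_a)\rtimes P(\widetilde U_a)\big)$. They agree after projection to $\prod_aP(\widetilde U_a)$, and this projection is a homology isomorphism by Lemma \ref{small lem}. So the two images of $z$ are homologous. A homology between them rests on finitely many equations, and in each coordinate these hold for all large $j$. Hence there is a family of positive integers $j=(j_a)$ with
\begin{equation}\label{rigid eq}
(\Phi_j)_*z=\Phi_*z.
\end{equation}

Since the sets $s^l(W)$ are disjoint, the formula
$$\Psi(f)(t,x)=\prod_{l=1}^{j}s^l\,f(t,l/j,x)\,s^{-l}$$
defines a homomorphism $\Psi:\prod_aP(\widetilde U_a)\to\Lambda$. Let $A(g)=\prod_{l=1}^{j-1}s^l(\varphi_{l/j}g)s^{-l}$. Then
$$\Psi\Phi(g)=A(g)\cdot s^jgs^{-j},\qquad\Psi\Phi_j(g)=sA(g)s^{-1}.$$
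By Lemma \ref{homology lem}(c) and (iii), applying $\Psi_*$ to \eqref{rigid eq} gives $A_*z=A_*z+\iota_*z$. So $\iota_*z=0$.

\medskip\noindent\emph{Arbitrary dimensions at least $4$.}
Each single group $G_a=P(E_a\times\Int W_a)$ is acyclic by the case just proved. Take $m_a$ from Lemma \ref{wreath lem}. The group $\prod_aG_a^{m_a}$ is $(k-1)$-acyclic by induction. By Lemma \ref{homology lem}(a), the image of $z$ in its $H_k$ is therefore a finite sum of classes $\pi_*w-w$ with $\pi\in\prod_a\mathfrak S_{m_a}$.

Map this group to $\Lambda$ by $(g_1,\dots,g_m)\mapsto\prod_ls^lg_ls^{-l}$. By Lemma \ref{perm lem}, precomposing this map with $\pi$ changes it by a conjugation of the kind in (iii). So each $\pi_*w-w$ maps to zero. The image of $z$ is $\iota_*z$, again by (iii). Thus $\iota_*z=0$, and the proof is complete.
\end{proof}

\begin{rem}
The proof does not identify $X'$. In particular, for $k=1$ it does not recover the explicit genus $3$ of \cite{Mann}. It also leaves open whether Theorem \ref{flat thm} holds for surface fibers, where Theorem \ref{product thm} fails in general.

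Theorem \ref{flat thm} has no analog with smooth holonomy. Let $L$ be the tautological line bundle on $\C P^4$. The sphere bundle of $L\oplus\R^2$ has a section along which the vertical tangent bundle has $p_1^2\neq0$, and this persists under any degree one map. By Bott's theorem \cite{Bott}, the real Pontryagin ring of the normal bundle of a smooth codimension $3$ foliation vanishes above degree $6$. So no such pullback is smoothly flat.
\end{rem}

\end{document}
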